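# On the Novikov complex of a real analytic closed one form

Claude

*Autonomous unpublished manuscript*

## (Arbitrary growth from dimension four on)

**Abstract.** Burghelea and Haller proved that the Novikov complex of a Morse–Smale pair $(\omega,g)$ is given by convergent Dirichlet series, and is determined by spectral geometry, whenever an invariant $\rho(\omega,g)$ is finite. They conjectured that it always is, and Novikov conjectured the convergence for real analytic data. We disprove both conjectures, with $\omega$ and $g$ real analytic, on every closed manifold of dimension $n\ge4$ and in every non-zero cohomology class. The incidence numbers can be made to outgrow any prescribed function, at all large scales, in any degree $2\le q\le n-1$.

**Contents**

0. Introduction
1. The results
2. The proof of Theorem 2
3. The proof of Theorem 3
4. The proof of Theorem 1 and Corollary 1

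## 0. Introduction

Consider a closed connected $n$-manifold $M$, a closed one form $\omega$ with non-degenerate zeros, and a Riemannian metric $g$. Assume that the stable manifolds $W^+_y$ and the unstable manifolds $W^-_x$ of $-\operatorname{grad}_g\omega$ meet transversally.

We keep the notation of [BH01]. Thus $\mathcal P(x,y)$ is the set of paths from $x$ to $y$, two paths being identified when $\omega$ has the same integral over both. This integral is written $[\omega](\hat\alpha)$. For zeros $x,y$ of indices $q,q-1$, the incidence number $I_q(x,y,\hat\alpha)$ counts with signs the trajectories in the class $\hat\alpha$.

Let $h^x$ be the primitive of $\omega$ on $W_x^-$ vanishing at $x$. Burghelea and Haller define $\rho(\omega,g)\in[0,\infty]$ as the infimum of those $a>0$ for which $e^{ah^x}$ is integrable over $W^-_x$ for all $x$. Their Theorem 2(3) says that
$$\sum_{\hat\alpha\in\mathcal P(x,y)}I_q(x,y,\hat\alpha)\,e^{s[\omega](\hat\alpha)}\tag{0.1}$$
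converges for $\operatorname{Re}s>\rho$. If $\rho<\infty$, their Theorem 4 recovers these series from the Witten Laplacians. They conjecture that $\rho$ is always finite, cf. also [BH04].

Convergence of (0.1) in some half plane is Novikov's exponential growth conjecture. Its versions are reviewed in [Pa99]. Arnold [A90] records one for generic data, while the one in Novikov's own paper [N93, p. 229] is for analytic forms.

Pajitnov [Pa98] proved rationality of the series for $C^0$-generic gradients of circle valued functions. In [BH08] it is shown that $\rho<\infty$ for a $C^0$-dense set of vector fields. Examples with infinite series are given in [LM18], and examples with arbitrarily small radius of convergence in [Pa19, Appendix 2].

The first purpose of this paper is to show that the hypothesis $\rho<\infty$ can neither be dropped nor be replaced by analyticity, on any manifold of dimension at least four and in any non-zero class. This is Theorem 1. It applies for instance to $T^4$ and $S^1\times S^3$.

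The mechanism is four dimensional, cf. Theorem 2. In a cross section of the flow, the unstable manifold of a zero of index 2 is a family of curves. We construct a flow in which an arc of this family is the limit, on a fixed complex domain, of other arcs of the family which wind around it more and more often. Each of these arcs has the same property. A rapidly convergent sequence of them has an analytic limit. We put such limits on the boundary of the stable manifold of a zero of index 1, and the winding numbers become incidence numbers.

The second purpose is to show that a local analytic flow of this kind can be implanted in an analytic gradient flow on a given closed manifold. This is Theorem 3.

Some of the ideas have precedents. Arbitrarily fast growth of intersections under analytic maps was found by Kozlovskii [K92]. Gignac [Gi14] obtains it, for local multiplicities, from a family of curves which accumulates on itself. Regluing a flow and then appealing to the uniqueness of analytic structures is familiar from analytic plugs [KK96].

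Three dimensional manifolds are not covered, because the construction needs linking of curves in a cross section. In particular we do not decide whether $\rho$ is finite for all analytic pairs in dimension three. We make no claim about generic pairs.

## 1. The results

"Analytic" means real analytic. Analytic structures are always compatible with the given smooth structure. We write $\mathbb T=\mathbb R/\mathbb Z$.

### 1.1 Analytic Morse–Smale pairs

A Morse–Smale pair in the sense of [BH01] satisfies the transversality condition above, and its metric is Euclidean in Morse charts around the zeros. An analytic metric with the latter property would be flat. We therefore impose the normal form on the vector field only.

**Definition 1.** An *analytic Morse–Smale pair* consists of an analytic Morse form $\omega$ and an analytic metric $g$, such that $\operatorname{grad}_g\omega=\operatorname{grad}_{g'}\omega'$ for some smooth Morse–Smale pair $(\omega',g')$ in the sense of [BH01] with $[\omega']=[\omega]$.

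The two pairs have the same incidence numbers. They also have the same $\rho$, since the functions $h^x$ differ by bounded amounts and the volume elements by bounded factors.

**Theorem 1.** *Let $M$ be a closed connected analytic manifold of dimension $n\ge4$, let $0\ne\xi\in H^1(M;\mathbb R)$ and let $2\le q\le n-1$. Let $A:[0,\infty)\to[0,\infty)$ be any non-decreasing function. Then there are an analytic Morse–Smale pair $(\omega,g)$ with $[\omega]=\xi$, and zeros $x,y$ of indices $q,q-1$, such that*
$$\max\bigl\{|I_q(x,y,\hat\alpha)|\ :\ [\omega](\hat\alpha)\ge-T\bigr\}>A(T)$$
*for all sufficiently large $T$.*

The restrictions on $\xi$ and $q$ are necessary. If $\xi=0$ there are finitely many trajectories from $x$ to $y$. If $q=1$ or $q=n$ there are at most two.

**Corollary 1.** *For $M$ and $\xi$ as above there is an analytic Morse–Smale pair with $[\omega]=\xi$ such that:*

1. *for suitable $x,y$ the series (0.1) diverges for every $s\in\mathbb C$;*
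2. *$\rho(\omega,g)=\infty$.*

*If $\xi$ is integral, then $\omega$ is the differential of an analytic Morse map $M\to\mathbb T$, and one of its Novikov incidence coefficients has radius of convergence zero.*

### 1.2 Models

**Definition 2.** A *model* $(N,X,\eta)$ consists of an analytic manifold $N$ without boundary, not necessarily compact, an analytic vector field $X$ and a smooth closed one form $\eta$, with the following properties.

1. The set $K$ of points whose trajectory is defined for all times is compact.
2. $\eta(X)<0$ away from the zeros of $X$. Around each zero there are analytic coordinates in which
$$X=\sum_{i\le k}z_i\partial_i-\sum_{i>k}z_i\partial_i,\qquad \eta=-\sum_{i\le k}z_i\,dz_i+\sum_{i>k}z_i\,dz_i.\tag{1.1}$$
3. The stable and unstable manifolds of the zeros meet transversally.

**Theorem 2.** *For every function $B:\mathbb N\to\mathbb R$ there are a four dimensional model $(N,X,\eta)$, zeros $x,y$ of indices $2,1$, a constant $c_0$ and integers $0=l_0<l_1<\cdots$ such that:*

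1. *there is a smooth embedding $\iota:N\to\mathbb T\times\mathbb R^3$ with $[\eta]=-\iota^*[dt]$;*
2. *the signed number $I(l)$ of trajectories from $x$ to $y$ with $-\int\eta=l+c_0$ satisfies $|I(l_k)|>B(l_{k+1})$ for all $k$.*

**Theorem 3.** *Let $M$ be a closed analytic manifold and $(N,X,\eta)$ a model of the same dimension. Let $\iota:N\to M$ be a smooth embedding and $\xi\in H^1(M;\mathbb R)$ a class with $\iota^*\xi=[\eta]$. Then there are an analytic Morse–Smale pair $(\omega,g)$ with $[\omega]=\xi$, and a smooth embedding $\iota'$ homotopic to $\iota$, such that:*

1. *$\iota'$ carries $X$ to $-\operatorname{grad}_g\omega$ on a neighborhood of $K$;*
2. *every trajectory joining two zeros in $\iota'(K)$ is contained in $\iota'(K)$.*

### 1.3 Analytic manifolds

We use two classical results.

**Fact 1** (Whitney, Morrey, Grauert; [Gr58], [H76, §2.5]). Every smooth manifold has an analytic structure. Every analytic manifold embeds analytically in a Euclidean space. Analytic maps between analytic manifolds are dense among the smooth ones in the strong $C^k$ topologies.

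**Fact 2** (Cartan's Theorems A and B; [C57], [Gr58]). The stalks of a coherent analytic sheaf on an analytic manifold are generated by global sections, and its first cohomology vanishes.

## 2. The proof of Theorem 2

### 2.1 Four blocks

Below $t,\theta\in\mathbb T$, the variable $v=v_1+iv_2$ runs through the closed unit disc, and all other coordinates run through $[-1,1]$. Consider four compact blocks with vector fields:
$$\begin{aligned}
Q_1&=\{(t,s,a_1,a_2)\}:&&\dot t=1,\quad \dot s=s\log2,\quad \dot a_i=-a_i\log 2,\\
Q_2&=\{(t,b,c,r)\}:&&\dot t=1,\quad \dot b=b,\quad \dot c=-c,\quad \dot r=\tfrac14r^5,\\
Q_3&=\{(t,\theta,r,u)\}:&&\dot t=\dot\theta=1,\quad \dot r=\tfrac14r^5,\quad \dot u=-\tfrac12r^2u-\tfrac14(2+r^2)u^3,\\
Q_4&=\{(p_1,p_2,v)\}:&&\dot p_i=p_i,\quad \dot v=-v.
\end{aligned}$$
Each field is transversal to all faces of its block and preserves the signs of the non-angular coordinates.

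For $Y=r^{-2}$ one has $\frac d{dt}Y^2=-1$. On $Q_3$ the function $(u^{-2}+Y)e^{2Y}$ is constant along trajectories. Put
$$D(Y)=\bigl((1+Y)e^{2Y-2}-1\bigr)^{-1/2},\qquad Y\ge1 .$$
This function decreases from $1$ to $0$. For positive $s,b,r,p_1$, the passages through the four blocks are
$$\begin{aligned}
(t,s,1,a_2)&\mapsto(t-\log_2s,\ 1,\ s,\ sa_2),\\
(t,b,1,r)&\mapsto\bigl(t+\tau,\ 1,\ b,\ (r^{-4}-\tau)^{-1/4}\bigr),&&\tau=-\log b<r^{-4}-1,\\
(t,\theta,r,1)&\mapsto\bigl(t+Y^2-1,\ \theta+Y^2-1,\ 1,\ D(Y)\bigr),&&Y=r^{-2},\\
(p_1,p_2,v)&\mapsto(1,\ p_2/p_1,\ p_1v),&&|p_2|<p_1 .
\end{aligned}\tag{2.1}$$

Denote by $F$ the open face $\{p_1=1\}$ of $Q_4$, with coordinates $(\phi,v)$, where $\phi=p_2$. In an exit face of each $Q_i$ we choose an open *window* $E_i$, and embed it in an entrance face of the next block:

| window | defined by | target face | embedding |
|---|---|---|---|
| $E_1\subset\{s=1\}$ | $\lvert t\rvert,\lvert a_1\rvert,\lvert a_2\rvert<\frac1{10}$ | $\{c=1\}\subset Q_2$ | $(t,b,r)=(a_1+a_2,\ t,\ a_1-t)$ |
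| $E_2\subset\{b=1\}$ | $\lvert c\rvert,\lvert r\rvert<1$ | $\{u=1\}\subset Q_3$ | $(t,\theta,r)=(t,\ c/4,\ r)$ |
| $E_3\subset\{r=1\}$ | $\lvert t\rvert,\lvert u\rvert<\frac14$ | $\{\lvert v\rvert=1\}\subset Q_4$ | $(p_1,p_2,v)=(t,\ u,\ e^{2\pi i\theta})$ |
| $E_4\subset F$ | $-\frac1{400}<\phi<\frac1{50}$, $\lvert v\rvert<\frac15$ | $\{a_1=1\}\subset Q_1$ | $(t,s,a_2)=(v_1,\ \frac1{100}-\phi-v_1^2-v_2^2,\ \pm v_2)$ |

On $E_1$ and $E_3$ we regard $t$ as a small real number. The sign in the last line is fixed in Lemma 1 and plays no other role.

Join each window to its image by a *tube* $E_i\times[0,1]$, carrying the unit vector field of the second factor. Let $N_0$ be the union of the tubes and the interiors of the blocks. Flow box charts along the ends of the tubes make $N_0$ an analytic manifold with an analytic vector field $X$. A trajectory ends when it reaches a face outside the windows and their images.

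The only zero is the center $x$ of $Q_4$. It has index 2, and its unstable manifold first meets $F$ in the axis $C=\{v=0\}$. Let $R$ be the first return map to $F$. It is an analytic embedding of an open subset of $E_4$ into $F$, and $W_x^-\cap F$ is the disjoint union of the curves $R^j(C)$, $j\ge0$.

**Observation 1.** There is no non-constant trajectory from $x$ to $x$. Indeed, a trajectory tending to $x$ has crossed $E_3$ at a point with $u=0$, and lies in $Q_3$ at all earlier times.

### 2.2 The form and the embedding

**Lemma 1.** *For one choice of the sign there are a closed form $\eta$ on $N_0$ satisfying Definition 2(2), and a smooth embedding $\iota:N_0\to\mathbb T\times\mathbb R^3$, with $[\eta]=-\iota^*[dt]$.*

*Proof.* Put $\eta=-dt$ on $Q_1,Q_2,Q_3$ and $\eta=\frac12d(|v|^2-p_1^2-p_2^2)$ on $Q_4$. On the tube over $E_2$, with tube coordinate $\tau$, put $\eta=-dt-d\tau$.

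Near the two ends of each other tube, the forms of the adjacent blocks are differentials of bounded functions which decrease along $X$. Subtract a large constant from the function at the far end. The two functions then extend to one on the tube with negative derivative along $X$, and we let $\eta$ be its differential.

The $\theta$-circle bounds in $Q_4$. Hence $H_1(N_0)$ is generated by the $t$-circles of $Q_1$ and $Q_2$, and by a loop $\Gamma$ passing once through the four tubes. The period of $\eta$ on the $t$-circles is $-1$. By enlarging one of the constants we make its period on $\Gamma$ an integer.

Write $\mathbb R^3=\mathbb C\times\mathbb R$. Let $\beta:[-1,1]\to(-\frac12,\frac12)$ be an embedding which is the identity on $[-\frac14,\frac14]$. Map the points of $Q_2$, $Q_3$, $Q_4$ respectively to
$$\bigl(t,(5-b)e^{\pi ic/2},r\bigr),\qquad\bigl(t,(2+u)e^{2\pi i\theta},r\bigr),$$
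$$\Bigl(\beta(p_1),\ (2+p_2)\frac{2v}{1+|v|^2},\ 2+(2+p_2)\frac{1-|v|^2}{1+|v|^2}\Bigr).$$
The images are disjoint. Corresponding points of $E_2$ and its target are joined by radial unit segments, and those of $E_3$ and its target by vertical unit segments. These segments embed the two tubes. By uniqueness of collars the resulting map can be made a smooth embedding across the ends of the tubes. The complement of the closure of its image is connected.

Embed $Q_1$ as the product of $\mathbb T$ with a distant cube. The remaining two tubes are 1-handles attached along 3-balls. Such a handle can be laid along any connecting arc in the complement, provided the orientations at its ends match. For $E_1$ we achieve this by reflecting the cube if necessary, and for $E_4$ by the choice of sign. Finally let the last arc wind around $\mathbb T$ so often that $-dt$ and $\eta$ have the same period on $\Gamma$. ∎

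### 2.3 Compactness

Put $Z_0=[\frac14,\frac12]\times\{|v|\le\frac15\}\subset F$. Call a trajectory of $N_0$ *relevant* if it is defined for all negative times, and either is defined for all positive times or ends on $Z_0$.

**Lemma 2.** *The relevant trajectories lie in a compact subset of $N_0\cup Z_0$.*

*Proof.* We first show that they cross each window within a compact subset.

*The window $E_3$.* Here $u\ge0$, because the trajectory either entered $Q_3$ through $\{u=1\}$ or has $u\equiv0$. If it then stays in $Q_4$, we have $t=u=0$. Otherwise it leaves $Q_4$ at $(u/t,te^{2\pi i\theta})\in E_4\cup Z_0$. In both cases $0\le u\le t\le\frac15$. It follows that a relevant trajectory meets $F$ only at points with $\phi\ge0$ or $v=0$.

*The window $E_4$.* The trajectory must enter $Q_1$ with $s\ge0$. If $v=0$ and $\phi<0$, then $\frac1{100}<s<\frac1{80}$. It would then leave $Q_1$ with $t=-\log_2s\in(6.3,6.7)$ and miss $E_1$. Hence $\phi\ge0$ and $\phi+|v|^2\le\frac1{100}$. In particular $s\le\frac1{100}$.

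*The window $E_1$.* By (2.1), $|a_2|\le a_1\le\frac1{100}$. This includes the trajectories whose whole past lies in $Q_1$. To continue, the trajectory must enter $Q_2$ with $b\ge0$ and $r\ge0$. Thus $0\le t\le a_1$.

*The window $E_2$.* By (2.1), $0\le c\le\frac1{100}$. Moreover either $r=0$, or $r>0$ and $D(r^{-2})\le\frac15$. So $r$ stays away from $\pm1$.

Now suppose that points of relevant trajectories converge to a boundary point $z$ of a block. The faces are transversal to the flow, so these trajectories enter or leave the block at points tending to $z$. Hence $z$ lies in $Z_0$, in one of the four compact sets just found, or in the image of one of them. ∎

By Sard's theorem we can choose
$$Z=J\times\{|v|\le\varrho\},\qquad J=[\phi_-,\phi_+]\subset(\tfrac14,\tfrac12),\qquad \tfrac1{10}<\varrho<\tfrac15,$$
so that $W^-_x\cap F$ is transversal to the faces of $Z$ and misses its edges.

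Given $z\in W_x^-\cap Z$, close up the trajectory from $x$ to $z$ by a segment in $Q_4$. The period of $-\eta$ on this loop is an integer, by Lemma 1. We call it the *level* of $z$. Levels are bounded below. Let $L_l$ be the set of points of level $l$. An orientation of $W_x^-$ orients all these curves.

**Lemma 3.** *Each $L_l$ is a disjoint union of finitely many compact arcs.*

*Proof.* The pairs $(j,\phi)$ with $R^j(\phi,0)\in L_l$ form a one dimensional submanifold with boundary of a countable union of lines. It suffices to show that it is compact.

Take a sequence of such pairs. The corresponding trajectory segments from $C$ to $Z$ lie in the compact set of Lemma 2, and $-\int\eta$ is bounded on them. Pass to a subsequence whose initial points converge. If the durations are bounded, a further subsequence converges to a segment of the same kind.

Otherwise the limit trajectory is defined for all positive times, stays in the compact set, and has finite $-\int\eta$. It must then tend to the zero $x$. This contradicts Observation 1. ∎

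Denote by $n_l$ the number of these arcs. For a continuous map $\psi:J\to\mathbb R^2=\mathbb C$ whose graph misses $L_l$, put
$$\operatorname{rot}_l(\psi)=\frac1{2\pi}\cdot\bigl(\text{total change of }\arg(v-\psi(\phi))\text{ along }L_l\bigr).$$
In the uniform topology, $\operatorname{rot}_l$ is a continuous function on an open set.

### 2.4 Helices

We now complexify the three real coordinates $(\phi,v_1,v_2)$ of $F$. A holomorphic map is called *real* if it takes real values at real points. Consider the sector
$$S=\{z\in\mathbb C:\ 0<|z|<1,\ |\arg z|<\tfrac1{20}\}.$$
Define $Y_m$ by $D(Y_m)=2^{-m}$. Then $Y_m\to\infty$. Since $D(Y)\le e^{1-Y}$, we have $Y_m\le m\log2+1$.

**Lemma 4.** *Let $P\subset S$ be compact. For all large $m$ there are a real holomorphic function $\gamma_m$ near $P$, and a real holomorphic map $\Phi_m$ from a neighborhood of $P\times\{0\}\subset\mathbb C\times\mathbb C^3$ to $\mathbb C^3$, such that:*

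1. *$\Phi_m(z,\delta)=R\bigl((\gamma_m(z),0)+\delta\bigr)$ for real $z,\delta$;*
2. *$\gamma_m(z)\to\frac1{100}$ and $\Phi_m(z,0)\to(z,0)$, uniformly on $P$;*
3. *for real $z\in P$, the $v$-component $v_m(z)$ of $\Phi_m(z,0)$ is non-zero and has argument $2\pi(Y_m-\log z)^2+o(1)$.*

*Proof.* Put
$$\tau=16^m-(Y_m-\log z)^2,\qquad \sigma=e^{-\tau},\qquad s=2^{-m-\sigma},\qquad\gamma_m(z)=\tfrac1{100}-s .$$
On $P$ we have $\operatorname{Re}\tau\ge16^m-O(m^2)$. Write $\varepsilon$ for any holomorphic term which is $O(\exp(-8^m))$ on $P$. Then
$$\sigma=\varepsilon,\qquad s=2^{-m}+\varepsilon,\qquad (s-\sigma)^{-4}=16^m+\varepsilon.$$
Define further
$$\begin{aligned}
Y&=\sqrt{(s-\sigma)^{-4}-\tau}=Y_m-\log z+\varepsilon,\\
p&=s+(s-\sigma)^{-4}-16^m=2^{-m}+\varepsilon,\\
\theta&=Y^2+\sigma/4=(Y_m-\log z)^2+\varepsilon .
\end{aligned}$$

Let $z$ be real, and follow the point $(\gamma_m(z),0)\in E_4$ by means of (2.1).

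- It enters $Q_1$ with $t=a_2=0$ and leaves with $(t,a_1,a_2)=(\sigma,s,0)$.
- It enters $Q_2$ with $(t,b,r)=(s,\sigma,s-\sigma)$ and leaves with $(t,c,r)=(s+\tau,\sigma,Y^{-1/2})$.
- It leaves $Q_3$ with angle $\theta$, with $u=D(Y)$, and with $t=s+\tau+Y^2-1\equiv p\pmod1$.

The formula for $D$ shows that $D(Y_m+\zeta)/D(Y_m)\to e^{-\zeta}$, locally uniformly for $\zeta\in\mathbb C$. Hence $D(Y)/p\to z$ uniformly on $P$. For large $m$ and real $z$ the three exit points therefore lie in their windows, and $0<D(Y)<p$. So the trajectory returns to $F$ at
$$\bigl(D(Y)/p,\ \ p\cos2\pi\theta,\ \ p\sin2\pi\theta\bigr).$$

For complex $z$ let $\Phi_m(z,0)$ be the same expression. Since $|\operatorname{Im}\theta|\le Y_m/10+O(1)$, its last two components are $O(2^{-m}2^{\pi m/5})$. As $\pi/5<1$, they tend to zero. This proves (2) and (3).

Finally fix $m$. The formulas we have composed involve logarithms, roots and reciprocals only of quantities which do not vanish for $z\in P$. The chosen branches therefore extend holomorphically when the initial point is moved by a small $\delta\in\mathbb C^3$. This defines $\Phi_m(z,\delta)$. The conditions for passing through the windows are open, so (1) holds on a sufficiently small neighborhood. ∎

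### 2.5 Strands

Fix a closed rectangle $\Omega\subset S$, symmetric about the real axis, which contains $J$ in its interior.

**Definition 3.** A *strand* is a real holomorphic map $\psi$ from a neighborhood of $\Omega$ to $\mathbb C^2$, with $|\psi|<\frac1{10}$ on $J$, which has the following property. There are $j\ge0$, a real holomorphic function $\gamma$ near $\Omega$ with values in $S$, and a real holomorphic map $\Phi$ near $\Omega\times\{0\}$, such that
$$\Phi(z,0)=(z,\psi(z)),\qquad\Phi(z,\delta)=R^j\bigl((\gamma(z),0)+\delta\bigr)\quad\text{for real }z,\delta.$$

The graph of a strand over $J$ is one of the arcs of some $L_l$. We call $l$ the level of the strand. For example, $\psi=0$ is a strand of level $0$.

**Lemma 5.** *Let $\psi$ be a strand of level $l$. There are strands $\psi_m$, with levels tending to infinity, such that $\psi_m\to\psi$ uniformly on $\Omega$ and $|\operatorname{rot}_l(\psi_m)|\to\infty$.*

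*Proof.* Let $j,\gamma,\Phi$ belong to $\psi$. They are defined over a slightly larger closed rectangle $\Omega'$. Apply Lemma 4 with $P=\gamma(\Omega')$, and put
$$\Psi_m(z,\delta)=\Phi\bigl(z,\ \Phi_m(\gamma(z),\delta)-(\gamma(z),0)\bigr).$$
For large $m$ this is defined near $\Omega'\times\{0\}$. At real points it equals $R^{j+1}\bigl((\gamma_m(\gamma(z)),0)+\delta\bigr)$. Moreover $\Psi_m(z,0)\to(z,\psi(z))$ uniformly on $\Omega'$.

By Rouché's theorem, the first component of $\Psi_m(\cdot,0)$ has a real holomorphic inverse $k_m$ near $\Omega$, and $k_m\to\operatorname{id}$. Define $\psi_m$ by
$$\Psi_m(k_m(z),0)=(z,\psi_m(z)).$$
For large $m$ this is a strand, with data $j+1$, $\gamma_m\circ\gamma\circ k_m$ and $\Psi_m(k_m(z),\delta)$. Clearly $\psi_m\to\psi$ on $\Omega$.

From now on all variables are real. The identity $R^j(\gamma(z),0)=(z,\psi(z))$ shows that $\gamma$ embeds a neighborhood of $J$ into $C$. Near the segment $\gamma(J)\times\{0\}$, the map $(v-\psi(\phi))\circ R^j$ is a submersion to $\mathbb R^2$ which vanishes on $C$. It therefore has the form $U(\phi,v)v$, with $U$ a continuous invertible $2\times2$ matrix. Consequently
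$$\psi_m(z)-\psi(z)=U_m(z)\,v_m\bigl(\gamma(k_m(z))\bigr),\qquad z\in J,$$
where $U_m(z)\to U(\gamma(z),0)$ uniformly. In particular $\psi_m-\psi$ has no zero on $J$.

By Lemma 4(3), the argument of $v_m(\gamma(k_m(z)))$ changes along $J$ by
$$-4\pi Y_m\Bigl(\log\frac{\gamma(\phi_+)}{\gamma(\phi_-)}+o(1)\Bigr).$$
This tends to infinity in absolute value. Up to sign, multiplication by $U_m$ alters it by a bounded amount. Indeed, in the polar decomposition of $U_m$, the positive factor turns every vector by less than $\pi/2$, and the orthogonal factors converge uniformly. So the contribution of the graph of $\psi$ to $\operatorname{rot}_l(\psi_m)$ tends to infinity in absolute value.

By Lemma 3, the other arcs of $L_l$ have positive distance from the graph of $\psi$. Their contributions therefore stay bounded. Each $L_{l'}$ with $l'\ne l$ also has positive distance from this graph. Thus the graph of $\psi_m$ eventually misses any given $L_{l'}$, including $L_l$, and the levels tend to infinity. ∎

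We construct strands $\psi^0,\psi^1,\dots$ with levels $0=l_0<l_1<\cdots$. Take $\psi^0=0$, and let $\psi^1$ be any strand of positive level. This pair satisfies the following condition on a pair $(\chi,\chi')$ of continuous maps on $J$:
$$|\chi|,|\chi'|<\tfrac1{10},\qquad \chi-\chi'\text{ has no zero}.\tag{2.2}$$

Suppose $\psi^k$ and $\psi^{k+1}$ are chosen. By Lemma 5 there is a strand $\psi^{k+2}$ of level $l_{k+2}>l_{k+1}$, as close to $\psi^k$ on $\Omega$ as we please, such that the pair $(\psi^{k+1},\psi^{k+2})$ satisfies
$$\begin{gathered}\text{both graphs miss }L_l\text{ for all }l\le l_k,\\
|\operatorname{rot}_{l_k}(\chi)-\operatorname{rot}_{l_k}(\chi')|>B(l_{k+1})+n_{l_k}.\end{gathered}\tag{2.3}$$

Conditions (2.2) and (2.3) are symmetric in $\chi,\chi'$ and open in the uniform topology. Each time one of them has been achieved, we require the sum of all later changes $\sup_\Omega|\psi^{i+2}-\psi^i|$ to be too small to destroy it. Then
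$$\chi_0=\lim\psi^{2k},\qquad\chi_1=\lim\psi^{2k+1}$$
exist uniformly on $\Omega$. They are therefore analytic near $J$. They satisfy (2.2), and (2.3) for every $k$. In particular their graphs over $J$ miss $W_x^-$.

### 2.6 The fifth block

Regard $v,\chi_0,\chi_1$ again as complex valued functions of real variables. On the complement of the two graphs in $Z$ put
$$\Theta=\arg\frac{v-\chi_0(\phi)}{\chi_1(\phi)-v}\in\mathbb R/2\pi\mathbb Z.$$
Choose a small $\vartheta$ which is a regular value of $\Theta$ on every $L_l$, and is not attained at an end point of any $L_l$. Put
$$\mu(\zeta)=\frac{e^{i\vartheta}\zeta}{1-\zeta+e^{i\vartheta}\zeta},\qquad\text{so that}\qquad\frac{\mu}{1-\mu}=e^{i\vartheta}\frac{\zeta}{1-\zeta}.$$
The formulas
$$\phi=\phi_-+w_1(\phi_+-\phi_-),\qquad v=\chi_0(\phi)+\mu(w_2+iw_3)\bigl(\chi_1(\phi)-\chi_0(\phi)\bigr)\tag{2.4}$$
define an analytic diffeomorphism from a thin open box around the square $[0,1]^2\times\{0\}$ onto an open set $E_5\subset Z_0$.

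For small $\vartheta$ the square is mapped into $Z$. Its sides $w_2=0,1$ go to the two graphs, and the rest goes onto $\Theta^{-1}(\vartheta)$. Thus $W_x^-$ misses the boundary of the square and is transversal to its interior.

Let $Q_5=[-\frac14,\frac54]^2\times[-1,1]^2$, with the vector field
$$\dot w_1=\tfrac1{2\pi}\sin2\pi w_1,\qquad\dot w_2=\tfrac1{2\pi}\sin2\pi w_2,\qquad\dot w_3=w_3,\qquad\dot w_4=-w_4.$$
Join $E_5$ by a tube to the face $\{w_4=1\}$, using the inverse of (2.4). Let $N$ be the union of $N_0$, this tube and the interior of $Q_5$.

The block $Q_5$ contains nine zeros. The coordinates $\tan\pi w_i$ or $\cot\pi w_i$, $i=1,2$, bring $X$ to the form (1.1) near each of them. The zero $y=(\frac12,\frac12,0,0)$ has index 1. A point of the entrance face stays in $Q_5$ if and only if it lies in the closed square. It tends to $y$ if and only if it lies in the open square.

We check Definition 2.

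1. Complete trajectories cross $E_5$ only in the closed square. So the proof of Lemma 2 shows that $K$ is relatively compact in $N$. Its closure is invariant and compact, hence equal to $K$.
2. On $Q_5$ let $\eta$ be the differential of a sum of four functions of one variable, each decreasing along the flow and of the form required by (1.1) near its critical points. Extend $\eta$ over the new tube as in Lemma 1.
3. Inside $Q_5$ the flow is a product of one dimensional flows with non-degenerate zeros, so transversality holds there. No trajectory leads from $Q_5$ to $x$, or from $x$ to $x$. All trajectories from $x$ to another zero end at $y$, and they are transversal.

The new tube and block form a ball attached along a 3-ball, and can be placed in an exterior collar of $Z_0$. So the embedding of Lemma 1 extends to $N$. This gives part (1) of Theorem 2.

The union of $Q_4$, the new tube and $Q_5$ is simply connected. Hence there is a constant $c_0$ such that a trajectory from $x$ to $y$ through a point of level $l$ has $-\int\eta=l+c_0$.

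The sign of this trajectory is the intersection sign of the oriented curve $L_l$ with the cooriented open square. Up to one overall sign, $I(l)$ is therefore the signed number of solutions of $\Theta=\vartheta$ on $L_l$. On each arc this number differs by less than $1$ from the total change of $\Theta/2\pi$. By (2.3),
$$|I(l_k)|\ge|\operatorname{rot}_{l_k}(\chi_0)-\operatorname{rot}_{l_k}(\chi_1)|-n_{l_k}>B(l_{k+1}).$$
This finishes the proof of Theorem 2. ∎

## 3. The proof of Theorem 3

Identify $N$ with an open subset of $M$. Its analytic structure is unrelated to that of $M$. We extend $X$ smoothly from a neighborhood of $K$, and then modify the extension so that it becomes analytic for a new analytic structure on $M$.

### 3.1 A smooth extension

We begin with a Lyapunov function for $K$, cf. [WY73]. Let $V\subset N$ be a compact neighborhood of $K$. The trajectory of a point $z\in V\setminus K$ leaves $V$ in positive or negative time. Take a thin flow box along it, containing $z$ and with one end outside $V$. This box misses $K$. It supports a smooth function $h_z$ with $Xh_z\le0$ on $V$ and $Xh_z(z)<0$, since the compensating increase can be placed outside $V$.

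A countable sum of such functions, with sufficiently small positive coefficients, gives $h\in C^\infty(M)$ which vanishes to infinite order on $K$ and satisfies $Xh<0$ on $V\setminus K$.

Perturb $h$ away from $V$ so that its critical points outside $K$ are non-degenerate and have distinct non-zero values. They are finite in number. Around each choose a Morse chart, declare it analytic, and put the vector field (1.1) there. A partition of unity gives a smooth vector field on $M$, again called $X$, which agrees with these fields near the new critical points and with the old field near $K$, and satisfies $Xh<0$ outside $K$ and these points.

List $K$ and the new critical points as $K_1,\dots,K_\nu$, with $h(K_1)>\dots>h(K_\nu)$. Let $\Sigma_i$ be a regular level set between $K_i$ and $K_{i+1}$, and put $\Sigma_0=\Sigma_\nu=\emptyset$. Let $M_i$ be the closed region between $\Sigma_{i-1}$ and $\Sigma_i$. The trajectories through $\Sigma_i$ form an open set $\Sigma_i\times\mathbb R\subset M$, on which $X=\partial_t$.

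### 3.2 Invariant analytic structures

Let $\Sigma$ be a closed smooth manifold and $O\subset\Sigma$ open. An analytic structure on $O\times\mathbb R$ is called *invariant* if $\partial_t$ is analytic.

**Lemma 6.**

1. *Let $P\subset O$ be compact. Every invariant structure on $O\times\mathbb R$ agrees, over a neighborhood of $P$, with an invariant structure on $\Sigma\times\mathbb R$.*
2. *Any two invariant structures on $\Sigma\times\mathbb R$ are related by an analytic isomorphism $G(z,t)=(\varphi(z),t+\lambda(z))$, with $(\varphi,\lambda)$ arbitrarily $C^1$-close to $(\operatorname{id},0)$. Given two finite collections of immersed submanifolds of $\Sigma$, one can arrange that $\varphi$ moves the first to a position transversal to the second.*

*Proof.* Given an invariant structure, local analytic cross sections define an analytic structure $\mathcal B$ on $O$. By Fact 1 there is an analytic function $t'$ with $|t'-t|<1$ and $\partial_tt'>0$. Its zero set is an analytic cross section $\{t=f(z)\}$, with $f$ smooth. So $(z,t)\mapsto(z,t-f(z))$ is an analytic isomorphism onto $(O,\mathcal B)\times\mathbb R$. Conversely, every pair $(\mathcal B,f)$ defines an invariant structure in this way.

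(1) Choose an analytic structure $\mathcal B_0$ on $\Sigma$. Approximate the inclusion $(O,\mathcal B)\to(\Sigma,\mathcal B_0)$ by an analytic map, and cut off the approximation outside a neighborhood of $P$. This gives a diffeomorphism of $\Sigma$ which is analytic from $\mathcal B$ to $\mathcal B_0$ near $P$. Pull back $\mathcal B_0$ by it, and extend $f$ smoothly from a neighborhood of $P$.

(2) Let the structures be given by $(\mathcal B,f)$ and $(\mathcal B',f')$. Choose an analytic diffeomorphism $\varphi:(\Sigma,\mathcal B)\to(\Sigma,\mathcal B')$ close to the identity. Compose it with the flows of finitely many analytic vector fields which span every tangent space. For generic small flow times this achieves the transversality, by Sard's theorem. Finally choose a $\mathcal B$-analytic function $f''$ close to $f-f'\circ\varphi$, and put $\lambda=f''-f+f'\circ\varphi$. ∎

**Lemma 7.** *Each $M_i$ lies in an open flow invariant set with an analytic structure $\mathcal A_i$, for which $X$ is analytic and which agrees with the given structure near $K_i$.*

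*Proof.* Let $V_0$ be a small neighborhood of $K_i$ on which $X$ is analytic. A trajectory segment which starts near $K_i$ and leaves $V_0$ lowers $h$ by a definite amount. So there is a smaller open neighborhood $V_1$ such that every segment with both ends in $V_1$ stays in $V_0$. The charts of $V_1$, transported by the flow, are then analytically compatible. They define an analytic structure on the union $\hat V_1$ of all trajectories meeting $V_1$.

Let $P\subset\Sigma_{i-1}$ be the compact set of points whose forward trajectory stays in $\{h\ge h(K_i)\}$. These trajectories tend to $K_i$, so $P\subset\hat V_1$. By Lemma 6(1) there is an invariant structure on $\Sigma_{i-1}\times\mathbb R$ which agrees with that of $\hat V_1$ over an open neighborhood $O$ of $P$.

The trajectories through the compact set $\Sigma_{i-1}\setminus O$ pass below the level $h(K_i)$ in bounded time. Hence they avoid some open neighborhood $V_2\subset V_1$ of $K_i$. The two structures therefore fit together on $\hat V_2\cup(\Sigma_{i-1}\times\mathbb R)$. This set contains $M_i$, because the backward trajectory of a point of $M_i$ either tends to $K_i$ or meets $\Sigma_{i-1}$. ∎

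### 3.3 Regluing

Fix $\epsilon>0$ so that the collars $\Sigma_i\times[-3\epsilon,3\epsilon]$ are disjoint. Both $\mathcal A_i$ and $\mathcal A_{i+1}$ restrict to invariant structures on $\Sigma_i\times\mathbb R$. Let $G_i=(\varphi_i,t+\lambda_i)$ be an isomorphism from the first to the second, as in Lemma 6(2).

Choose a diffeomorphism $H_i$ of $\Sigma_i\times\mathbb R$, $C^1$-close to the identity, which is the identity for $t\le-\epsilon$ and equals $G_i$ for $t\ge\epsilon$. On the collar use the vector field $(H_i)_*\partial_t$ and the analytic structure $(H_i)_*\mathcal A_i$. These agree with $X$ and $\mathcal A_i$ for $t<-2\epsilon$, and with $X$ and $\mathcal A_{i+1}$ for $t>2\epsilon$. On the part of $M_i$ outside the collars keep $X$ and $\mathcal A_i$.

We obtain an analytic structure $\mathcal A$ on $M$ and an $\mathcal A$-analytic vector field, once more called $X$. It is unchanged near the $K_i$. If the $G_i$ are close enough to the identity, $Xh<0$ still holds outside $\bigcup K_i$. Since $h$ is constant on $K$, every trajectory joining two zeros in $K$ lies in $K$. Along such trajectories transversality holds by hypothesis.

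For the other trajectories we choose the $G_i$ in the order $i=1,2,\dots$. The passage through the $i$-th collar is the map $\varphi_i$. The traces on its upper end of the unstable manifolds of the zeros in $K_1,\dots,K_i$ depend only on the earlier choices. The traces on its lower end of the stable manifolds of the zeros in $K_{i+1}$ depend on none of the choices. By Lemma 6(2) we can make the two transversal. Then all stable and unstable manifolds of $X$ meet transversally.

By Fact 1 there is a diffeomorphism of $M$, close to the identity, which is analytic from $\mathcal A$ to the original structure. Transport everything by it, and let $\iota'$ be its restriction to $N$. It remains to exhibit $X$ as a gradient.

### 3.4 The forms and the metrics

*The smooth pair.* Choose a closed form $\omega_0\in\xi$ which equals $\eta$ near $K$ and vanishes near the other zeros. For large $\Lambda$, the form $\omega'=\omega_0+\Lambda\,dh$ satisfies $\omega'(X)<0$ away from the zeros. Near the zeros outside $K$ it has the form (1.1), after rescaling the coordinates.

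Near a zero in $K$ we have $\eta(X)=-|z|^2$, while $h$ vanishes to infinite order. Multiply $h$ by a cutoff function of $|z|/\epsilon'$ which vanishes near $0$ and equals $1$ on $[1,\infty)$. The derivative of the product along $X$ is $O(|z|^3)$, uniformly in $\epsilon'$. So for small $\epsilon'$ the inequality $\omega'(X)<0$ survives, and $\omega'$ has the form (1.1) near every zero.

Away from the zeros, a metric with $g'(X,\cdot)=-\omega'$ is obtained by making $X$ orthogonal to $\ker\omega'$, of squared length $-\omega'(X)$. Near the zeros the Euclidean metric is a solution. A partition of unity gives a Morse–Smale pair $(\omega',g')$ in the sense of [BH01], with $X=-\operatorname{grad}_{g'}\omega'$.

*The analytic form.* By Fact 1, $\xi$ contains an analytic form $\omega_1$, a real combination of differentials of analytic maps $M\to\mathbb T$. Write $\omega'=\omega_1+df$. Approximate $f$ in the $C^2$ topology by an analytic function $f_1$. After a small correction by a polynomial in the coordinates of an analytic embedding, $f_1$ has the same 2-jets as $f$ at the zeros.

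Put $\omega=\omega_1+df_1$. Then $|\omega-\omega'|$ is at most a small multiple of the distance to the zeros. Hence $\omega(X)<0$ away from the zeros, and $\omega=\omega'+O(|z|^2)$ near them. So $\omega$ is an analytic Morse form in the class $\xi$.

*The analytic metric.* The equation
$$g(X,\cdot)=-\omega\tag{3.1}$$
has positive definite analytic solutions locally; for related results see [BM22]. Away from the zeros, use the same recipe as for $g'$. Near a zero, the components of $X$ generate the maximal ideal. So the analytic form $\omega'-\omega$ can be written as $T(\cdot,X,X)$, with $T$ an analytic tensor symmetric in its last two arguments. Then
$$g(u,v)=\langle u,v\rangle+T(u,v,X)+T(v,u,X)-T(X,u,v)$$
solves (3.1), and it is Euclidean at the zero.

Choose a finite open cover with such solutions $g_\alpha$. Their differences are sections of the coherent sheaf $\mathcal K$ of analytic symmetric 2-tensors annihilating $X$. By Fact 2, equation (3.1) has a global analytic symmetric solution $g_0$, not necessarily positive. By Fact 2 and compactness, $\mathcal K$ is generated by finitely many global sections $\sigma_k$.

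After refining the cover, each $g_\alpha-g_0$ is a combination of the $\sigma_k$. Patching the $g_\alpha$ by a partition of unity therefore gives a positive definite solution
$$g_0+\sum_kb_k\sigma_k$$
with smooth coefficients $b_k$. Replace the $b_k$ by close analytic approximations. The result is an analytic metric satisfying (3.1). This finishes the proof of Theorem 3. ∎

## 4. The proof of Theorem 1 and Corollary 1

*Proof of Theorem 1.* Choose an orientation preserving loop in $M$ on which $\xi$ has a negative period $-\kappa$. One exists, since any loop traversed twice preserves orientation. By general position we may take it embedded. It has a tubular neighborhood $\mathbb T\times\mathbb R^{n-1}$, on which $\xi=-\kappa[dt]$.

Suppose first that $q\le n-2$. Apply Theorem 2 with $B(l)=A(l^2)$. Take the product of the resulting model with the cube $(-1,1)^{n-4}$, equipped with the vector field and the form (1.1) of index $q-2$. Multiply the sum of the two forms by $\kappa$. After rescaling the charts at the zeros, this is again a model.

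Its trajectories from $(x,0)$ to $(y,0)$ are those of $N$, with the same signs up to a common factor. These two zeros have indices $q$ and $q-1$. The product embeds in $\mathbb T\times\mathbb R^{n-1}\subset M$, and its form represents the restriction of $\xi$.

Theorem 3 gives an analytic Morse–Smale pair $(\omega,g)$ in the class $\xi$, with exactly the same trajectories between these two zeros and the same signs. The pull back of $\omega$ is cohomologous to the form of the model. So there is a constant $c_1$ such that the trajectories counted by $I(l)$ are exactly those with $-\int\omega=\kappa l+c_1$. We obtain classes $\hat\alpha_k\in\mathcal P(x,y)$ with
$$[\omega](\hat\alpha_k)=-\kappa l_k-c_1,\qquad|I_q(x,y,\hat\alpha_k)|>A(l_{k+1}^2).$$

For large $T$ choose $k$ with $\kappa l_k+c_1\le T<\kappa l_{k+1}+c_1$. Then $[\omega](\hat\alpha_k)\ge-T$ and $T\le l_{k+1}^2$. Hence $|I_q(x,y,\hat\alpha_k)|>A(T)$.

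For $q=n-1$, apply the case $q=2$ to the class $-\xi$ and replace $\omega$ by $-\omega$. The reversed trajectories run from a zero of index $n-1$ to one of index $n-2$. They all lie in the image of the model, which is connected and orientable. Reversal therefore changes their signs by a common factor, and the estimate is preserved. ∎

*Proof of Corollary 1.* Apply Theorem 1 with $A(T)=e^{T^2}$. For every $s$ and every large $T$, the series (0.1) has a term of absolute value at least $e^{T^2-|s|T}$. Its terms are unbounded, which proves (1) and the assertion on the radius of convergence.

For the smooth pair $(\omega',g')$ of Definition 1, the series differs only by a non-zero factor. By [BH01, Theorem 2(3)] it converges whenever $\operatorname{Re}s>\rho(\omega',g')$. Hence $\rho(\omega,g)=\rho(\omega',g')=\infty$. ∎
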